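\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rb}{\bar\rho}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
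\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Families of number fields with prescribed $p$-class group in degree prime to $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\ge 7$ be a regular prime. We prove that every finite abelian $p$-group is the $p$-class group of infinitely many number fields whose Galois closure has degree prime to $p$. The degree of the fields depends only on $p$ and the rank of the group. For minus class groups of CM fields the same holds for every prime $p\ge7$.
\end{abstract}

\section{Introduction}

The construction of number fields with a given group inside the class group begins with Nagell \cite{Nag22}, who treated cyclic groups and imaginary quadratic fields. Yamamoto \cite{Yam70} reached rank two, and Nakano \cite{Nak85} obtained every finite abelian group as a subgroup in every sufficiently large degree. Much recent work specializes torsion classes on curves. In this way Kulkarni \cite{Kul18} found infinitely many cubic fields of $2$-rank at least $8$, and Gillibert and Levin \cite{GL19} raised the bound to $11$. All of these results are lower bounds. The heuristics of Cohen, Lenstra and Martinet \cite{CL84,CM90} concern the exact structure of the $p$-class group, for primes $p$ not dividing the order of the Galois group.

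The exact structure can be controlled when $p$ divides the degree, because genus theory is then available. Yahagi \cite{Yah78} used cyclic $p$-extensions to realize every finite abelian $p$-group as a $p$-class group, and Ozaki \cite{Oza11} prescribed the whole $p$-class field tower. Without genus theory the known results mostly concern the trivial group. Class numbers prime to $p$ were obtained for imaginary quadratic fields by Hartung, Horie and Wiles \cite{Har74,Hor87,Wil15}, and relative versions hold under hypotheses on a totally real base field \cite{Nai91,Hoa26}. Only recently did Bhargava, Shankar, Siad and Swaminathan \cite{BSSS26} show that infinitely many cubic fields have $2$-rank exactly $1$. As they explain, the difficulty is to show that a structure which produces ideal classes does not produce too many. To our knowledge there was no prime $p$ for which every $p$-group, or even every $p$-rank, was known to occur in degree prime to $p$.

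Let $p\ge 7$ be a prime, let $r\ge1$, and let $A$ be a finite abelian $p$-group of rank at most $r$. We prove that there are infinitely many fields of each of the following kinds, all with Galois closure of degree prime to $p$.
\begin{enumerate}[(1)]
\item CM fields of degree $2^r(p-1)$ whose $p$-class group is the direct sum of $A$ and the $p$-class group of $\Q(\zeta_p)$. \emph{If $p$ is regular, the $p$-class group is exactly $A$} (Corollary \ref{cor:main}).
\item Totally real fields of degree $2^{r-1}(p-1)$ whose class group has $p$-rank exactly $r$, provided that Vandiver's conjecture holds for $p$ (Corollary \ref{cor:real}). This covers all $p<2^{31}$ with $p\ge7$ \cite{HHO17}.
\item CM fields of degree $2^r$ whose minus $p$-class group is exactly $A$, with no further condition on $p$ (Corollary \ref{cor:minus}).
\end{enumerate}
The degrees are independent of the exponent of $A$, but they grow with its rank. So we do not settle the conjecture that $p$-ranks are unbounded in each fixed degree \cite[Conjecture 1.1]{GL19}. Our method also omits the primes $2$, $3$ and $5$.

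The fields are built in towers, one cyclic factor at a time. Each step combines Nagell's idea, that an element generating the $n$-th power of an ideal should give a class of order $n$, with the use of the trace formula as in \cite{Hor87,Nai91,Wil15}. We write down Hecke operators for which every term of the trace formula contains an element of Nagell's kind, and is therefore divisible by $n$. If the normalized trace is not divisible by $np$, then in some term this element accounts for the whole minus $p$-class group. To compute the trace, we show in Section 2 how to isolate one eigenform from all congruences, by the method of Ramakrishna and Khare \cite{Ram02,Kha03}, and then deform it as in the work of Hida and of Taylor and Wiles \cite{Hid89,TW95}. Section 3 compares the two sides of the trace formula. Section 4 builds the towers, using reflection to control the totally real subfields.

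\section{Elliptic curves, Galois deformations, and quaternionic modular forms}

Throughout, $p\ge7$ is a prime. We write $\Cl_p(F)$ for the Sylow $p$-subgroup of the class group of $F$, and $\rk_p$ for the $p$-rank. For a quadratic extension $K/k$, let $\Cl_p(K/k)$ be the subgroup of $\Cl_p(K)$ on which $\Gal(K/k)$ acts by $-1$. Thus $\Cl_p(K)\cong\Cl_p(k)\oplus\Cl_p(K/k)$.

Let $G_k$ be the absolute Galois group of $k$, let $\chi$ be the $p$-adic cyclotomic character, and let $\omega$ be its reduction modulo $p$. At a finite place $v$ we have a decomposition group $G_v$, an arithmetic Frobenius $\Frob_v$, and a valuation ring $\cO_v$ with uniformizer $\varpi_v$ and residue field of order $q_v$. Characters of $G_v$ are viewed as characters of $k_v^\times$ by class field theory, with $\varpi_v$ corresponding to $\Frob_v$.

\begin{definition}
A totally real number field $k$ is \emph{admissible} if it is obtained from $\Q$ by a tower of cyclic extensions of degrees prime to $p$, and each completion of $k$ above $p$ embeds in $\Q_p(\zeta_p)$.
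\end{definition}

The fields $\Q$ and $\Q(\zeta_p)^+$ are admissible. The Galois closure of a tower of cyclic extensions of degrees prime to $p$ is solvable of degree prime to $p$. In Sections 2 and 3 we fix an admissible field $k$ and a finite Galois extension $M/\Q$ containing $k(\zeta_p)$. We also fix distinct primes $\ell,\ell'>p$ that split completely in $M$.

\begin{lemma}\label{lem:curve}
There is an elliptic curve $E/\Q$ with $a_p(E)=2$ whose discriminant $d_E$ is squarefree, prime to $p$, and divisible by $\ell\ell'$. The image of the representation $\rb\colon G_k\to\GL_2(\F_p)$ on $E[p]$ contains $\SL_2(\F_p)$.
\end{lemma}

\begin{proof}
The curve $y^2+y=x^3+ax+b$ has discriminant $d_E=-64a^3-27(4b+1)^2$. Every elliptic curve over $\F_p$ has such an equation, and by Deuring's theorem one of them has trace $2$. Prescribe $a$ and $b$ modulo $p$ accordingly. Require also that $3\nmid a$, and that $a\equiv-3$ and $4b+1\equiv 8+\ell\ell'$ modulo $(\ell\ell')^2$. Then $d_E$ is prime to $6p$, and $d_E\equiv-432\ell\ell'$ modulo $(\ell\ell')^2$. For fixed $a$, the discriminant is a separable quadratic polynomial in $b$ with no fixed square divisor on the resulting progression. Hence it takes squarefree values there \cite{Ric33}.

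Such a curve is semistable. If $G_\Q\to\GL_2(\F_p)$ were not surjective, its semisimplification would be $1\oplus\omega$ \cite[\S5.4, Proposition 21]{Ser72}. This would force $a_p(E)\equiv1\pmod p$. The last claim follows because $\SL_2(\F_p)$ is perfect and $k$ has solvable Galois closure.
\end{proof}

Let $\Sigma$ be the set of places of $k$ dividing $d_E$. At $v\in\Sigma$, inertia acts through $\rb$ by a nontrivial unipotent group, since $p\nmid v(d_E)$. Choose a place $v_1\nmid pd_E$ at which $\rb(\Frob_{v_1})$ has eigenvalues $2$ and $1/2$. In particular $q_{v_1}\equiv1\pmod p$. Let $V$ consist of $v_1$ and the places above $p$.

For each $v\in V$, the restriction $\rb|_{G_v}$ has an unramified quotient character $\psi_v$ with $\psi_v(\Frob_v)=2$. Above $p$ this uses that the residue field is $\F_p$. The character $\omega|_{G_v}$ cuts out a trivial or totally ramified extension, so
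\begin{equation}\label{eq:generic}
\psi_v^2\ne 1\quad\text{and}\quad\psi_v^2\ne\omega\qquad(v\in V).
\end{equation}
Put
\[
\Delta_v=\cO_v^\times/\cO_v^{\times p},\qquad \Delta=\prod_{v\in V}\Delta_v,\qquad \Lambda=\Z_p[\Delta].
\]

\begin{definition}\label{def:type}
Let $Q$ be a finite set of finite places outside $\Sigma\cup V$ at which $\rb(\Frob_v)$ has eigenvalues $1$ and $-1$. A deformation $\rho$ of $\rb$ is \emph{of type $Q$} if it has determinant $\chi$, is unramified at finite places outside $\Sigma\cup V\cup Q$, and satisfies the following conditions.
\begin{enumerate}[(a)]
\item For $v\in\Sigma$, inertia acts by upper unipotent matrices in some basis.
\item For $v\in Q$, we have $\rho|_{G_v}\cong\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$.
\item For $v\in V$, we have $\rho|_{G_v}\cong\left(\begin{smallmatrix}\chi\theta_v^{-1}&*\\0&\theta_v\end{smallmatrix}\right)$, where $\theta_v$ lifts $\psi_v$ and $\theta_v^p$ is unramified.
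\end{enumerate}
We call $\rho$ \emph{basic} if moreover every $\theta_v$ is unramified.
\end{definition}

In (b) and (c) the two residual characters are distinct. So these are deformation conditions, and $\theta_v$ is determined by $\rho$. Let $R_Q$ be the universal deformation ring of type $Q$. The characters $\theta_v|_{\cO_v^\times}$ make it a $\Lambda$-algebra, and its quotient $R_Q^0$ by the augmentation ideal of $\Lambda$ classifies basic deformations. By \eqref{eq:generic} the extension in (c) splits at $v_1$, so the basic condition there says just that $\rho$ is unramified.

The next proposition is a version of Khare's construction \cite{Kha03}. We use places with $q_v\equiv-1\pmod p$, as in \cite{Tho16}, because $\omega$ will often have order $2$ on $G_k$.

\begin{proposition}\label{prop:rigid}
There is a set $Q$ such that $R_Q^0=\Z_p$.
\end{proposition}

\begin{proof}
Let $\ad^0$ be the trace zero adjoint representation of $\rb$, and let $L_v\subset H^1(G_v,\ad^0)$ be the tangent space of the basic local condition. We use the following standard facts; see \cite[\S1]{Tay03} and \cite[\S\S2.2, 2.4]{CHT08}.
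\begin{itemize}
\item At $v\in\Sigma$, and at unramified places, the condition is liftable and $\dim L_v=h^0(G_v,\ad^0)$.
\item At $v\mid p$, by \eqref{eq:generic}, the condition is liftable and $\dim L_v=h^0(G_v,\ad^0)+[k_v:\Q_p]$.
\item If all local conditions are liftable and both the Selmer group and the dual Selmer group vanish, then the universal ring is $\Z_p$.
\end{itemize}
At $v\in Q$, decompose $\ad^0=\fh\oplus\fn\oplus\fn^-$ into diagonal, upper and lower triangular matrices. Frobenius acts on these lines by $1,-1,-1$. The condition at $v$ is liftable, since by Kummer theory the extension classes in (b) form a free module of rank one over the coefficient ring. Its tangent space is the line $L_v=H^1(G_v,\fn)$, while the unramified classes form the line $H^1(G_v,\fh)$. So $\dim L_v=h^0(G_v,\ad^0)$ here too.

Each real place has $h^0(G_v,\ad^0)=1$, and $\ad^0$ and $\ad^0(1)$ have no $G_k$-invariants. Wiles's formula \cite[\S2.3]{DDT97} now shows that, for every $Q$, the Selmer and dual Selmer groups have the same dimension $s$. It suffices to lower $s$, when it is positive, by adding a place to $Q$.

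Let $\xi$ and $\eta$ be cocycles representing nonzero classes in the Selmer group and its dual, and let $N=k(E[p])$. We have $H^1(\SL_2(\F_p),\ad^0)=0$ since $p\ge7$ \cite[Lemma 2.48]{DDT97}. Hence $\xi$ and $\eta$ restrict to nonzero equivariant homomorphisms on $G_N$. The modules $\ad^0$ and $\ad^0(1)$ are absolutely irreducible under $\SL_2(\F_p)$, and they are not isomorphic under $G_k$ because $\omega\ne1$. So $(\xi,\eta)$ maps $G_N$ onto $\ad^0\oplus\ad^0(1)$. By Chebotarev's theorem there is a new place $v$ whose Frobenius acts on $N$ as a complex conjugation, such that $\xi(\Frob_v)$ has a nonzero component in $\fh$ and $\eta(\Frob_v)$ has a nonzero component in $\fn^-(1)$.

Then $\xi$ is nonzero in $H^1(G_v,\ad^0)$, and $\eta$ is not orthogonal to $L_v$. Enlarge the unramified condition at $v$ by $L_v$. The dual Selmer group drops by one dimension, so by Wiles's formula the Selmer group does not change. The Selmer group for $Q\cup\{v\}$ is therefore contained in the one for $Q$, and it does not contain $\xi$.
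\end{proof}

Fix such a set $Q$ and a place $w\mid\ell'$. Let $B$ be the totally definite quaternion algebra over $k$ whose set of finite ramified places is $\Sigma\cup Q$ or $(\Sigma\cup Q)\setminus\{w\}$, as parity requires. Let $\cG$ be the algebraic group with $\cG(k)=B^\times/k^\times$. Since $B$ is ramified above $\ell$,
\begin{equation}\label{eq:avoid}
\text{no quadratic extension of $k$ inside $B$ embeds in $M$.}
\end{equation}
In particular $\cG(k)$ has no element of order $p$, since a representative of such an element would generate $k(\zeta_p)$.

For $v\in V$, choose $m_v\ge1$ with $1+\varpi_v^{m_v}\cO_v\subset\cO_v^{\times p}$. Consider the monoid of matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ over $\cO_v$ with $c\in\varpi_v^{m_v}\cO_v$, $d\in\cO_v^\times$ and $\det g\neq0$. On this monoid,
\[
\kappa_v(g)=\det(g)/d^2\in k_v^\times/k_v^{\times p}
\]
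is multiplicative. Let $\cU_v\subset\PGL_2(k_v)$ be the image of the invertible elements with $\kappa_v=1$. At the ramified places of $B$, let $\cU_v$ be the image of the units of the maximal order. If $B$ is split at $w$, let $\cU_w$ be an Iwahori subgroup. At all other finite places put $\cU_v=\PGL_2(\cO_v)$. Let $\cU=\prod\cU_v$, and let $S$ be the module of $\Z_p$-valued functions on the finite set $\cG(k)\backslash\cG(\A_f)/\cU$, where $\A_f$ is the ring of finite adeles of $k$.

Let $\T\subset\operatorname{End}(S)$ be the commutative $\Z_p$-algebra generated by the following double coset operators:
\begin{itemize}
\item $T_v$, given by $\diag(\varpi_v,1)$, for $v\notin\Sigma\cup V\cup Q$;
\item the involution $W_v$, given by a uniformizer of $B_v$, for $v\in Q$;
\item $[t]_v$, given by $\diag(t,1)$, for $v\in V$ and nonzero $t\in\cO_v$.
\end{itemize}
We have $[t]_v[t']_v=[tt']_v$ already as double cosets. Write $U_v=[\varpi_v]_v$. The operators $[t]_v$ with $t$ a unit define an action of $\Delta$ on $\cG(k)\backslash\cG(\A_f)/\cU$. The stabilizer of a point is a $p$-group and a quotient of a finite subgroup of $\cG(k)$, so it is trivial. Hence \emph{$S$ is a free $\Lambda$-module}.

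We recall the facts about automorphic forms that we need.

\begin{proposition}[\cite{JL70,Car86,Wil88,Hid89}]\label{prop:facts}
Let $\pi$ be an infinite-dimensional automorphic representation of $\cG$ contributing to $S\otimes\overline\Q_p$. It occurs with multiplicity one and is determined by the eigenvalues of the $T_v$. There is a representation $\rho_\pi\colon G_k\to\GL_2(\overline\Q_p)$ of determinant $\chi$, unramified at each finite $v\notin\Sigma\cup V\cup Q$, such that $\Tr\rho_\pi(\Frob_v)$ is the eigenvalue of $T_v$. Suppose that $\rho_\pi$ lifts $\rb$.
\begin{enumerate}[(a)]
\item For $v\in\Sigma$, the space $\pi_v^{\cU_v}$ is a line and inertia acts unipotently in $\rho_\pi$.
\item For $v\in Q$, the space $\pi_v^{\cU_v}$ is a line. If $W_v=1$ on it, then $\rho_\pi$ satisfies Definition \ref{def:type}(b).
\item For $v\in V$, the operator $U_v$ on $\pi_v^{\cU_v}$ has at most one eigenvalue reducing to $2$, counted with multiplicity. If it has one, then $\rho_\pi$ satisfies Definition \ref{def:type}(c), and $[t]_v$ acts on the eigenline by $\theta_v(t)$.
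\end{enumerate}
\end{proposition}

For the multiplicity in (c), the part of $\pi_v^{\cU_v}$ on which $U_v$ is invertible embeds in the Jacquet module. So $U_v$ has at most two nonzero eigenvalues, and if there are two, their product is $q_v\not\equiv4\pmod p$.

\begin{proposition}\label{prop:hecke}
There is a maximal ideal $\m$ of $\T$, containing no $U_v$, such that $\Lambda\to\T_\m$ is an isomorphism and $S_\m$ is free of rank one over $\Lambda$. There is a deformation $\rho\colon G_k\to\GL_2(\Lambda)$ of type $Q$ with $\Tr\rho(\Frob_v)=T_v$ and $\theta_v(t)=[t]_v$.
\end{proposition}

\begin{proof}
Proposition \ref{prop:rigid} gives a basic deformation $\rho_0\colon G_k\to\GL_2(\Z_p)$ of type $Q$. The curve $E$ is modular over $k$, by \cite{BCDT01} and cyclic base change \cite{Lan80}. Thus $\rho_0$ is totally odd and ordinary of weight two, and its reduction is irreducible, distinguished above $p$, and has an ordinary modular lift with the same residual quotient characters. The theorem of Skinner and Wiles \cite[Theorem 5.1]{SW01} says that such a representation is modular. So $\rho_0$ comes from a cuspidal Hilbert eigenform of parallel weight two with trivial central character.

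By local-global compatibility \cite{Car86,Sai09}, this form is an unramified twist of the Steinberg representation at the places of $\Sigma$, and it is unramified outside $\Sigma\cup Q$. Above $p$ this uses $\psi_v^2\ne1$. At $v\in Q$ the local component is generic and $\rho_0|_{G_v}$ has semisimplification $\chi\oplus1$, so it is the Steinberg representation. The Jacquet--Langlands correspondence now gives an eigenvector in $S\otimes\overline\Q_p$ on which $\Delta$ and the $W_v$ act trivially and each $U_v$ has eigenvalue reducing to $2$. Let $\m$ be the corresponding maximal ideal.

As $\rb$ is irreducible, no one-dimensional representation contributes to $S_\m$. By Proposition \ref{prop:facts}, the space $S_\m\otimes\overline\Q_p$ is a sum of lines with distinct eigencharacters. So $\T_\m$ is reduced and has the same $\Z_p$-rank as $S_\m$. The $\rho_\pi$ glue to a deformation over $\T_\m$ \cite{Car94}, which is of type $Q$ because each $\rho_\pi$ is. The resulting map of $\Lambda$-algebras $R_Q\to\T_\m$ is surjective, since its image contains the $T_v$ and $[t]_v$, and $W_v=1$ in $\T_\m$.

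Since $R_Q^0=\Z_p$, Nakayama's lemma shows that $\Lambda\to R_Q$ is surjective. The composite $\Lambda\to\T_\m$ is also injective, because $S_\m$ is a nonzero direct summand of a free module over the local ring $\Lambda$. Comparing $\Z_p$-ranks finishes the proof.
\end{proof}

\begin{corollary}\label{cor:image}
The image of $\rho$ contains $\SL_2(\Lambda)$.
\end{corollary}

\begin{proof}
Write $\m$ also for the maximal ideal of $\Lambda$, and put $H=\rho(G_{k(\zeta_{p^\infty})})\subset\SL_2(\Lambda)$. This closed subgroup maps onto $\SL_2(\F_p)$. By \cite[Proposition 2]{Bos86}, it suffices to show that it maps onto $\SL_2(\Lambda/\m^2)$. Its image there meets the kernel $\ad^0\otimes\,\m/\m^2$ of reduction in $\ad^0\otimes\, Y$, for some subspace $Y\subset\m/\m^2$.

Suppose $Y$ is proper. Then $\Lambda$ has a quotient $\Lambda'$, isomorphic to $\Z/p^2$ or to $\F_p[\epsilon]/(\epsilon^2)$, such that the image of $H$ in $\SL_2(\Lambda')$ maps isomorphically onto $\SL_2(\F_p)$. The first case is impossible because $\SL_2(\Z/p^2)\to\SL_2(\F_p)$ does not split \cite[IV.3.4]{Ser68}. In the second case, the class of $\rho\otimes\Lambda'$ in $H^1(G_k,\ad^0)$ is inflated from $\Gal(k(E[p],\zeta_{p^\infty})/k)$. This group has $\SL_2(\F_p)$ as a normal subgroup, for which $H^0$ and $H^1$ of $\ad^0$ vanish. So $\rho\otimes\Lambda'$ is the trivial deformation, and every $\theta_v$ is unramified over $\Lambda'$. Then $\Delta$ maps to $1$ in $\Lambda'$, which contradicts the surjectivity of $\Lambda\to\Lambda'$.
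\end{proof}

\section{Recovering class groups from traces of Hecke operators}

Fix a power $n$ of $p$, allowing $n=1$. For $v\notin\Sigma\cup V\cup Q$, define the spherical Hecke operator $T_v^{(n)}=D_n(T_v,q_v)$, where $D_n$ is the integer polynomial with $D_n(X+Y,XY)=X^n+Y^n$. We will use three properties of $T_v^{(n)}$. It is congruent to $T_v^n$ modulo $p$. Its image in $\T_\m=\Lambda$ is $\Tr\rho(\Frob_v^n)$. Its Satake transform is $q_v^{n/2}(X^n+X^{-n})$.

\begin{definition}
Let $\delta\in\Delta$. An \emph{$(n,\delta)$-operator} is a Hecke operator of the form
\[
\phi=\delta^{-1}\cdot\prod_{v\in V}U_v^{ne_v}\cdot\prod_{v\in Q}W_v^{e_v}\cdot\prod_{v\notin\Sigma\cup V\cup Q}\bigl(T_v^{(n)}\bigr)^{e_v},
\]
where the $e_v$ are nonnegative integers, almost all zero, and $e_v\ge1$ for $v\in V$.
\end{definition}

We first find such an operator whose trace has small valuation.

\begin{lemma}\label{lem:spectral}
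If $n>1$, then for every $\delta\ne1$ there is an $(n,\delta)$-operator $\phi$ with
\[
\Tr(\phi\mid S)\not\equiv0\pmod{np\,|\Delta|}.
\]
If $n=1$, the same holds for some $\delta\in\Delta$.
\end{lemma}

\begin{proof}
Let $\T'\subset\T$ be the $\Z_p$-subalgebra generated by the $T_v^{(n)}$, $U_v^n$ and $W_v$. It contains the idempotent $e$ that projects onto $S_\m$. Indeed, the ring endomorphism $z\mapsto z^{np}$ of $\T/p$ sends each generator of $\T$ into the image of $\T'$. So some $z\in\T'$ is congruent to $e$ modulo $p$. The powers $z^{p^j}$ converge to $e$, and $\T'$ is closed.

For $z\in\Lambda$, let $c_\delta(z)$ be the coefficient of $\delta$. By Proposition \ref{prop:hecke},
\[
\Tr(\delta^{-1}z\mid S_\m)=|\Delta|\,c_\delta(z).
\]
Let $u=\prod_{v\in V}U_v^n$, which is a unit in $\Lambda$. It suffices to show that $c_\delta(z)\not\equiv0\pmod{np}$ for $z=u$ or for some $z=uT_v^{(n)}$. For then $\delta^{-1}ez$ is a $\Z_p$-linear combination of $(n,\delta)$-operators, and one of them has the required trace. If $n=1$, some coefficient of the unit $u$ is prime to $p$, and we are done.

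Suppose $n>1$, and put $y=2\delta-1\in\Lambda^\times$. Since $\delta$ has order $p$, the binomial theorem gives $y^p=1+pb$ with $b\in\Lambda$ and $c_\delta(b)=2$. Hence $y^{\pm n}\equiv1\pm nb\pmod{np}$. By Corollary \ref{cor:image} and Chebotarev's theorem, there is a place $v\notin\Sigma\cup V\cup Q$ such that $\rho(\Frob_v)$ is conjugate to $\diag(2y,(2y)^{-1})$ modulo $np$. At this place,
\[
T_v^{(n)}\equiv(2^n+2^{-n})+(2^n-2^{-n})\,nb\pmod{np}.
\]
Because $\Delta$ has exponent $p$, every $p$-th power in $\Lambda$ lies in $\Z_p+p\Lambda$. So $u\equiv u_0\pmod p$ with $u_0\in\Z_p^\times$. As $2^n-2^{-n}\equiv3/2\pmod p$, we obtain
\[
c_\delta\bigl(uT_v^{(n)}\bigr)\equiv(2^n+2^{-n})\,c_\delta(u)+3u_0n\pmod{np}.
\]
So $c_\delta(u)$ and $c_\delta(uT_v^{(n)})$ are not both divisible by $np$.
\end{proof}

We turn to the geometric side. An $(n,\delta)$-operator is given by a compactly supported $\cU$-bi-invariant function $\phi=\prod\phi_v$ on $\cG(\A_f)$ with integer values. For $v\in V$, the factor $\phi_v$ is the characteristic function of $\cU_v\diag(t_v,1)\cU_v$, where $t_v=\varpi_v^{ne_v}\delta_v^{-1}$ and $\delta_v$ is represented by a unit.

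\begin{lemma}\label{lem:local}
Let $v\in V$. Every element of the support of $\phi_v$ is conjugate under $\cU_v$ to an element $\diag(t,1)$ with $t\in t_v\cO_v^{\times p}$.
\end{lemma}

\begin{proof}
The element is represented by a matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in the monoid of Section 2, with $v(\det g)=ne_v>0$ and $\kappa_v(g)=t_v$. Thus $a\in\varpi_v\cO_v$. By Hensel's lemma, $g$ has eigenvalues $d'\equiv d\pmod{\varpi_v^{m_v}}$ and $a'\in\varpi_v\cO_v$. The matrix of eigenvectors
\[
\begin{pmatrix}1&b/(d'-a)\\ c/(a'-d)&1\end{pmatrix}
\]
lies in $\cU_v$ and conjugates $g$ to $\diag(a',d')$. The ratio $t=a'/d'=\det(g)/d'^2$ has valuation $ne_v$, and its class modulo $p$-th powers is $\kappa_v(g)$.
\end{proof}

\begin{proposition}\label{prop:geometric}
Let $\phi$ be an $(n,\delta)$-operator. There is a finite sum decomposition
\[
\Tr(\phi\mid S)=|\Delta|\sum_{\gamma}a_\gamma\,\bigl|\Cl_p(K_\gamma/k)\bigr|,\qquad a_\gamma\in\Z_p,
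\]
in which each $K=K_\gamma$ is a CM quadratic extension of $k$ inside $B$, split at every place of $V$. Moreover $K$ contains an element $x$ of norm $1$ over $k$ such that
\begin{enumerate}[(a)]
\item the ideal $(x)$ is the $n$-th power of a fractional ideal;
\item for each $v\in V$, one of the two embeddings $K\to k_v$ sends $x$ into $t_v\cO_v^{\times p}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $\cU$ volume $1$. The quotient $\cG(k)\backslash\cG(\A_f)$ is compact, and integrating the kernel of $\phi$ over the diagonal gives
\[
\Tr(\phi\mid S)=\sum_\gamma\operatorname{vol}\bigl(Z_\gamma(k)\backslash Z_\gamma(\A_f)\bigr)\int_{Z_\gamma(\A_f)\backslash\cG(\A_f)}\phi(g^{-1}\gamma g)\,dg.
\]
Here $\gamma$ runs over the finitely many conjugacy classes of $\cG(k)$ that have an adelic conjugate in the support of $\phi$, and $Z_\gamma$ is the centralizer. We discard the terms whose integral vanishes.

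Represent $\gamma$ by $\alpha\in B^\times$. By Lemma \ref{lem:local}, $\alpha$ is not central. The field $K=k(\alpha)$ is a CM extension because $B$ is definite. The same lemma shows that $K$ is split at $V$ and that $x=\alpha/\bar\alpha$ satisfies (b). In particular $x\ne-1$, so $Z=Z_\gamma$ is the torus with $Z(k)=K^\times/k^\times$. Give the maximal compact subgroup $Z^c=\prod Z_v^c$ of $Z(\A_f)$ volume $1$.

The global volume is then
\[
\bigl|Z(k)\backslash Z(\A_f)/Z^c\bigr|\big/\bigl|Z(k)\cap Z^c\bigr|.
\]
The denominator is the order of a finite subgroup of $\cG(k)$, so it is prime to $p$. The unit ideles of $K$ map to a subgroup of $Z^c$ whose index is a power of $2$. So the $p$-part of the numerator is the order of the cokernel of $\Cl_p(k)\to\Cl_p(K)$, which is $|\Cl_p(K/k)|$.

The integral is the product over all finite places of the integers
\[
O_v=\sum_{g\in Z(k_v)\backslash\cG(k_v)/\cU_v}\phi_v(g^{-1}\gamma g)\,\bigl[Z_v^c:Z(k_v)\cap g\,\cU_vg^{-1}\bigr].
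\]
Let $v\in V$. In each nonzero term, Lemma \ref{lem:local} lets us choose $g$ so that $g^{-1}Zg$ is the diagonal torus. The index is then $[\cO_v^\times:\cO_v^{\times p}]=|\Delta_v|$. So $\prod O_v$ is divisible by $|\Delta|$, which gives the formula.

It remains to prove (a). The element $x$ is a unit at each prime of $K$ that is not split over $k$. This includes the primes where $B$ ramifies. Above $V$ its valuations are $\pm ne_v$. If $B$ and $K$ are both split at $w$, then $\gamma$ is conjugate into the compact group $\cU_w$, so $x$ is a unit above $w$. At any other split place $v$, the function $\phi_v$ is spherical and $\gamma$ is conjugate to $\diag(x,1)$. By the integral formula for the Satake transform, $O_v$ is a multiple of the coefficient of $X^{v(x)}$ in $(X^n+X^{-n})^{e_v}$. As $O_v\ne0$, we have $n\mid v(x)$.
\end{proof}

For a quadratic extension $K/k$ with character $\varepsilon_K$, let
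\[
\mathcal H(K/k)\subset H^1(G_k,\mu_p\otimes\varepsilon_K)
\]
be the subgroup of classes that are unramified at every finite place. This group will control the real part of the towers in Section 4.

\begin{theorem}\label{thm:step}
Let $k$ be admissible, let $M/\Q$ be a finite Galois extension containing $k(\zeta_p)$, and let $n\ge1$ be a power of $p$. There is a CM quadratic extension $K/k$, not contained in $M$ and split at every place above $p$, such that
\[
\Cl_p(K/k)\cong\Z/n\qquad\text{and}\qquad\mathcal H(K/k)=0.
\]
If $n>1$, the same holds with the last condition replaced by $\dim_{\F_p}\mathcal H(K/k)=1$.
\end{theorem}

\begin{proof}
Take $\delta$ and $\phi$ as in Lemma \ref{lem:spectral}. By Proposition \ref{prop:geometric}, there is a pair $(K,x)$ as described there for which $|\Cl_p(K/k)|$ divides $n$. By \eqref{eq:avoid}, $K$ is not contained in $M$, and so $\zeta_p\notin K$.

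Kummer theory identifies $H^1(G_k,\mu_p\otimes\varepsilon_K)$ with the minus part of $K^\times/K^{\times p}$. Let $\mathcal V$ be the subgroup of this minus part consisting of the classes whose valuations are all divisible by $p$. Since $K$ is CM and $\zeta_p\notin K$, the minus part of $\cO_K^\times/\cO_K^{\times p}$ is trivial. So extracting the $p$-th root of a principal ideal gives an isomorphism
\begin{equation}\label{eq:kummer}
\mathcal V\cong\Cl_p(K/k)[p].
\end{equation}
The group $\mathcal H(K/k)$ consists of the elements of $\mathcal V$ that are unramified above $p$. If $n=1$, then $\mathcal V=0$ and we are done.

Suppose $n>1$, and write $(x)=\fa^n$. Then $x\in\mathcal V$. At each $v\in V$, the image of $x$ in $k_v^\times/k_v^{\times p}$ is $\delta_v^{\pm1}$. As $\delta\ne1$, the element $x$ is not a $p$-th power, so $\fa^{n/p}$ is not principal by \eqref{eq:kummer}. Thus $\fa$ has order exactly $n$ in $\Cl_p(K/k)$, and this group is cyclic of order $n$. It follows that $x$ generates $\mathcal V$.

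We are still free to choose $\delta\ne1$. For $v\mid p$, the unramified classes in $H^1(G_v,\mu_p)$ form a space of dimension $h^0(G_v,\mu_p)$, while $\Delta_v$ has dimension $h^0(G_v,\mu_p)+[k_v:\Q_p]$. So we can take $\delta_v$ to be a ramified class, and then $\mathcal H(K/k)=0$. Alternatively, since $q_{v_1}\equiv1\pmod p$, we can take $\delta_{v_1}\ne1$ and $\delta_v=1$ for all $v\mid p$. Then $x$ is a local $p$-th power above $p$, and $\mathcal H(K/k)=\mathcal V$ has dimension $1$.
\end{proof}

\section{Families of number fields from towers of quadratic extensions}

Theorem \ref{thm:step} provides one cyclic factor. To add another we form a compositum of two CM extensions, which contains a new totally real field. The class group of that field is controlled by the reflection principle of Scholz and Leopoldt.

\begin{lemma}\label{lem:tower}
Let $k$ be admissible, and let $F$ and $K$ be distinct CM quadratic extensions of $k$. Suppose that $K/k$ is split at every place above $p$, and that each completion of $F$ above $p$ embeds in $\Q_p(\zeta_p)$. Put $F'=FK$, and let $k'$ be the third quadratic extension of $k$ in $F'$.
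\begin{enumerate}[(a)]
\item The field $k'$ is admissible, and each completion of $F'$ above $p$ embeds in $\Q_p(\zeta_p)$.
\item $\Cl_p(F'/k')\cong\Cl_p(F/k)\oplus\Cl_p(K/k)$.
\item $\Cl_p(F')\cong\Cl_p(F)\oplus\Cl_p(K/k)\oplus\Cl_p(k'/k)$.
\item If $F=k(\zeta_p)$, then $\rk_p\Cl_p(k'/k)=\dim_{\F_p}\mathcal H(K/k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $k'$ is totally real, and $F'$ has the same completions above $p$ as $F$. This proves (a). Since $p$ is odd, $\Cl_p(F')$ is the sum of its four eigenspaces under $\Gal(F'/k)$. These are $\Cl_p(k)$, $\Cl_p(F/k)$, $\Cl_p(K/k)$ and $\Cl_p(k'/k)$, which gives (b) and (c).

In case (d), the character of $k'/k$ is $\omega\varepsilon_K$. So restriction identifies $H^1(G_k,\mu_p\otimes\varepsilon_K)$ with the minus part of $\operatorname{Hom}(G_{k'},\F_p)$. A class is unramified if and only if its restriction is, because $p\nmid[k':k]$. By class field theory, $\mathcal H(K/k)\cong\operatorname{Hom}(\Cl_p(k'/k),\F_p)$.
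\end{proof}

\begin{corollary}\label{cor:main}
Let $p\ge7$ be a prime, let $r\ge1$, and let $A$ be a finite abelian $p$-group of rank at most $r$. There are infinitely many CM fields $F$ of degree $2^r(p-1)$, with Galois closure of degree prime to $p$, such that
\[
\Cl_p(F)\cong A\oplus\Cl_p(\Q(\zeta_p)).
\]
In particular, $\Cl_p(F)\cong A$ if $p$ is regular.
\end{corollary}

\begin{proof}
Write $A=\Z/n_1\oplus\dots\oplus\Z/n_r$, allowing $n_i=1$. Start with $k_0=\Q(\zeta_p)^+$ and $F_0=\Q(\zeta_p)$. Given an admissible field $k_{i-1}\supset k_0$ and $F_{i-1}=k_{i-1}(\zeta_p)$, Theorem \ref{thm:step} provides $K_i\neq F_{i-1}$ with
\[
\Cl_p(K_i/k_{i-1})\cong\Z/n_i,\qquad\mathcal H(K_i/k_{i-1})=0.
\]
Let $F_i=F_{i-1}K_i$, and let $k_i$ be its maximal totally real subfield, so that $F_i=k_i(\zeta_p)$. By Lemma \ref{lem:tower}, the field $k_i$ is admissible and $\Cl_p(F_i)\cong\Cl_p(F_{i-1})\oplus\Z/n_i$. So $F=F_r$ has the required degree and class group. It is a tower of cyclic extensions of degrees prime to $p$, so its Galois closure has degree prime to $p$.

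At the last step we may take $M$ to contain any given finite list of fields. Then $F$ is isomorphic to none of them, so there are infinitely many such $F$.
\end{proof}

\begin{corollary}\label{cor:real}
Let $p\ge7$ be a prime and let $r\ge1$. There are infinitely many totally real fields $k$ of degree $2^{r-1}(p-1)$, with Galois closure of degree prime to $p$, such that
\[
\rk_p\Cl_p(k)=r+\rk_p\Cl_p(\Q(\zeta_p)^+).
\]
\end{corollary}

\begin{proof}
Repeat the previous construction with every $n_i=p$, choosing $K_i$ so that $\mathcal H(K_i/k_{i-1})$ has dimension $1$. By Lemma \ref{lem:tower}(d), each $\Cl_p(k_i/k_{i-1})$ has rank exactly $1$. Take $k=k_r$. It is not contained in the field $M$ used at the last step, because $K_r\subset k_r(\zeta_p)$ and $\zeta_p\in M$. So again there are infinitely many such fields.
\end{proof}

\begin{corollary}\label{cor:minus}
Let $p\ge7$ be a prime, let $r\ge1$, and let $A$ be a finite abelian $p$-group of rank at most $r$. There are infinitely many CM fields $F$ of degree $2^r$, with Galois closure of $2$-power degree, such that $\Cl_p(F/F^+)\cong A$, where $F^+$ is the maximal totally real subfield.
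\end{corollary}

\begin{proof}
Write $A=\bigoplus\Z/n_i$ as before. Theorem \ref{thm:step} over $\Q$ gives an imaginary quadratic field $F_1$, split at $p$, with $\Cl_p(F_1)\cong\Z/n_1$. Given $F_{i-1}$, apply the theorem over $F_{i-1}^+$ with $n=n_i$ and $M\supset F_{i-1}$ to obtain $K_i$, and put $F_i=F_{i-1}K_i$. By Lemma \ref{lem:tower}(a) and (b), the field $F_i^+$ is admissible and
\[
\Cl_p(F_i/F_i^+)\cong\Z/n_1\oplus\dots\oplus\Z/n_i.
\]
The field $F=F_r$ is a tower of quadratic extensions, so its Galois closure has $2$-power degree. Varying $M$ gives infinitely many.
\end{proof}

The cyclotomic field is needed only for Lemma \ref{lem:tower}(d). Without reflection, we would have to control the class groups of the two quadratic extensions $K/k$ and $k'/k$ at once, and each term of the trace formula involves only one of them. This is the reason for the regularity hypothesis in the last assertion of Corollary \ref{cor:main}.

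\begin{question}
Let $p$ be an irregular prime, or let $p\le5$. Is every finite abelian $p$-group the $p$-class group of a number field of degree prime to $p$?
\end{question}

\end{document}
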